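\documentclass{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\scl}{\mathrm{scl}}
\newcommand{\tree}{{\mathcal T}}
\newcommand{\norm}[1]{{\|{#1}\|}}
\newcommand{\gen}[1]{{\langle{#1}\rangle}}

\title[On prime decompositions of knotted surfaces]{On prime decompositions of knotted surfaces in the 4-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

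\begin{abstract}
We show that Schubert's unique factorization theorem fails for orientable
knotted surfaces in the $4$-sphere, in every genus at least two. From genus
three on, a single surface can have infinitely many prime decompositions.
The prime factors are told apart by the stable commutator lengths of their slopes.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{Sec-introduction}

Every classical knot is a connected sum of prime knots, and by a theorem of
Schubert the summands are unique up to order. Whether surfaces in the
$4$-sphere $S^4$ obey a similar law is a basic problem about which little is
known; see \cite{Me} for a recent account. Uniqueness has long been known to
fail for nonorientable surfaces \cite{Vi}. For orientable surfaces in $S^4$ we
know of no counterexample in the literature, either to uniqueness or to the
cancellation law. In this paper we disprove both.

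By a \emph{knotted surface} we mean a closed, connected, oriented, locally flat
surface in $S^4$. We write $K\cong K'$ if two such surfaces are
\emph{equivalent}, that is, related by a homeomorphism of $S^4$ preserving all
orientations. We write $K\approx K'$ if they are smooth and smoothly isotopic.
A knotted surface $K$ is \emph{prime} if it is not the unknotted sphere, and if
$K\cong A\#B$ forces $A$ or $B$ to be equivalent to the unknotted sphere. The
unknotted torus $U$ is an example.

Our main result, Theorem~\ref{main}, provides smooth surfaces
$K_0,K_1,K_2,\ldots$ of genus two which are prime and pairwise inequivalent,
and which satisfy:
$$K_0\#U\,\approx\,K_1\#U\,\approx\,K_2\#U\,\approx\,\cdots.$$
Thus in every genus at least three, some surface has infinitely many prime
decompositions. As the isotopies are smooth and the inequivalences are
topological, cancellation fails in both categories.

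The difficulty in such a statement is to distinguish the summands. They
necessarily have the same knot group, meridian and peripheral subgroup, since
adding $U$ changes none of these. We use an idea of Liu, Ni, Sun and Wang
\cite{LNSW}, who measured a slope of a knotted torus by its stable commutator
length in the knot group, and bounded this seminorm from below for satellites.
The same measurement makes sense for a slope (an essential simple closed curve)
$c$ on any knotted surface. It is sensitive to adding $U$, because more
elements of the group are represented by simple curves afterwards. In
Section~\ref{Sec-satellites} we introduce a class of satellites and prove a
Schubert type formula for them. In Section~\ref{Sec-twistSpun} this yields, for
every nonseparating slope $c\subset K_n$:
$$\norm{c}_{K_n}\,=\,\kappa\,n\,|c\cdot b|.$$
Here $b$ is a fixed nonseparating slope, and $\kappa>0$ does not depend on $n$.

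One might hope to rescue a weaker form of uniqueness, and
Section~\ref{Sec-misc} rules out two candidates. First, it does not help to
disregard unknotted summands. There are four prime tori with pairwise
nonisomorphic groups such that:
$$T_1^*\#T_2\,\approx\,T_1\#T_2^*,$$
and this surface of genus two has no unknotted torus summand, even stably
(Theorem~\ref{exchange}). Secondly, the number of factors is not determined:
for every $g\geq3$, some surface is both a sum of two primes and a sum of $g$
primes (Theorem~\ref{lengths}).

Section~\ref{Sec-bg} reviews earlier work, and Section~\ref{Sec-slopes} collects
the tools. We do not decide whether knotted spheres and knotted tori themselves
factor uniquely. This is among the questions of Section~\ref{Sec-questions}.

\section{Background}\label{Sec-bg}

This section places the problem in context and records where our methods come
from. The proofs do not depend on it.

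\subsection{Factorization of knots}
Horst Schubert proved the existence and uniqueness of prime decompositions of
classical knots in 1949 \cite{Sc}. For knotted $n$-spheres in $S^{n+2}$,
uniqueness was disproved by Cherry Kearton when $n=3$ \cite{Kea}, and by Eva
Bayer in higher dimensions \cite{Ba}; see also \cite{BHK}. Those examples rest
on algebraic classifications of simple knots, which have no counterpart when
$n=2$.

Existence is a matter of accessibility of the knot group, as in the work of
Dunwoody and Fenn \cite{DF}. For a knotted surface, the genus bounds the number
of summands which are not spheres, and \cite{BF} bounds the number of summands
with noncyclic group. The remaining summands are unknotted spheres by
\cite[Theorem 11.7A]{FQ}. Hence prime decompositions always exist. It is unknown
whether the unknotted sphere is a sum of two smoothly knotted spheres
(cf.~\cite{Me}), and this is why we define primeness topologically.

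\subsection{Sums of knotted surfaces}
In 1973, Oleg Viro found a knotted sphere whose sum with an unknotted projective
plane is unknotted \cite{Vi}. Nothing of this kind can happen to an orientable
summand with noncyclic group in an orientable sum, because the group of each
summand then injects. Later work has concentrated on surfaces which do not
split. Following Charles Livingston, call $K$ \emph{stably irreducible} if it
does not become equivalent to a surface of smaller genus after unknotted tori
are added to both. Livingston constructed stably irreducible surfaces and
indecomposable surfaces \cite{Liv1,Liv2}. Recent nonorientable examples are due
to Lidman and Piccirillo \cite{LP}, to Meier \cite{Me}, and to Hughes, Kim,
Miller and Nahm \cite{HKMN}. In other $4$-manifolds, many exotic surfaces become
smoothly isotopic after one unknotted torus is added \cite{BS}, but those
surfaces are topologically equivalent from the start.

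\subsection{Slopes and generating systems}
The seminorm of \cite{LNSW} was designed to restrict the mapping classes of a
knotted torus which extend over $S^4$. That line has been continued in higher
genus by Qiling Liu \cite{Liu}, with a seminorm on homology, and by Weizhe Niu
\cite{Niu}, with amalgams over $\ZZ^2$ similar to ours. Such amalgams already
occur in \cite{Liv2}.

Jeffrey Boyle's classification of $1$-handles \cite{Bo} lets us turn generating
systems of a group into surfaces. Our examples are therefore modelled on
phenomena of Nielsen equivalence: the infinitely many generating pairs of the
trefoil group \cite{DP}, and the unnecessarily large generating systems of
\cite{Ev}. Nielsen inequivalence alone does not suffice for us, since a
homeomorphism of surfaces need not respect the handles. In genus two we overcome
this with the hyperelliptic involution, which March\'e and Wolff used in a
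related way for representations into $\mathrm{PSL}(2,\RR)$ \cite{MW}. In higher
genus we use a planarity argument which goes back to Otal \cite{Ot}. The idea
that one handle can serve two summands at once appears in Miyazaki's work on
unknotting numbers \cite{Miy}.

\section{Slopes and handles}\label{Sec-slopes}

In this section, we define the seminorm of a slope, and describe how peripheral
data behave under handle attachment and connected sum.

\subsection{The seminorm of a slope}
A knotted surface $K$ has a tubular neighborhood, unique up to ambient isotopy
\cite[Section 9.3]{FQ}. Let $X_K$ be its exterior, and let $\pi_K$ be the
fundamental group of $X_K$, based on the boundary. Write $\mu\in\pi_K$ for the
meridian and $\pi'_K$ for the commutator subgroup. Up to homotopy, the circle
bundle $\partial X_K\to K$ has a unique section which induces zero in
$H_1(X_K)\cong\ZZ$ (cf.~\cite[Lemma 3.1]{LNSW}). It defines the \emph{push-off}
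homomorphism:
$$\rho_K:\,\pi_1(K)\to\pi'_K.$$
We denote its image by $L_K$. The peripheral subgroup of $\pi_K$ is
$\gen{\mu}\times L_K$.

For an element $q$ of the commutator subgroup of a group $G$, let $\cl_G(q)$ be
the least number of commutators with product $q$, and let
$\scl_G(q)=\lim_{d\to\infty}\cl_G(q^d)/d$. This number is invariant under
conjugation and does not increase under homomorphisms, and
$\scl_G(q^k)=|k|\,\scl_G(q)$. By \cite[Proposition 2.10]{Ca}:
\begin{equation}\label{surfaceFormula}
2\,\scl_G(q)\,=\,\inf_F\,\frac{\chi_-(F)}{d(F)}.
\end{equation}
Here $F$ runs over compact oriented surfaces mapped to a space with fundamental
group $G$, so that $\partial F$ covers a loop representing $q$ with total degree
$d(F)>0$. The quantity $\chi_-(F)$ is the sum of $\max\{-\chi,0\}$ over the
components of $F$.

\begin{definition}
The \emph{seminorm} of a slope $c\subset K$ is:
$$\norm{c}_K\,=\,2\,\scl_{\pi_K}(\rho_K(c)).$$
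\end{definition}

For tori, this is the seminorm of \cite[Section 4]{LNSW}. A homeomorphism of
pairs respects push-offs, whatever it does to orientations. So the set of
seminorms of the nonseparating slopes is a topological invariant of $(S^4,K)$.

\subsection{Attaching handles}
Suppose $K$ is smooth and $h\in\pi'_K$. Represent $h$ by an embedded arc which
meets $K$ only at its endpoints, both in a small disk at the base point. Tubing
$K$ along this arc, compatibly with the orientation, gives a smooth surface
$K+h$ whose genus is larger by one. Several handles can be attached along
disjoint arcs, in any order. We use the same letter for an element and for its
image in a quotient group. The following facts are due to Boyle \cite{Bo}; see
also \cite{HK}.

\begin{lemma}\label{handles}
With the notation above:
\begin{enumerate}
\item The smooth isotopy class of $K+h$ depends only on the double coset
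$L_KhL_K$. If $h\in L_K$, then $K+h\approx K\#U$.
\item The group $\pi_{K+h}$ is the quotient of $\pi_K$ by the relation
$[\mu,h]=1$, and $L_{K+h}$ is generated by the images of $L_K$ and $h$.
\end{enumerate}
\end{lemma}

Let $S$ be a smooth knotted sphere and $K=S+h_1+\cdots+h_g$. Abstractly, $K$
bounds the handlebody $H$ made of a ball and the $g$ handles. The cores of the
handles give a basis $x_1,\ldots,x_g$ of the free group $\FF_g=\pi_1(H)$.

\begin{lemma}\label{words}
The homomorphism $\rho_K$ is the composition of $\pi_1(K)\to\FF_g$ with the
homomorphism $x_i\mapsto h_i$.
\end{lemma}

\begin{proof}
The belt circle of a handle bounds a cocore disk whose interior misses $K$, so
its push-off is trivial. Hence $\rho_K$ factors through $\FF_g$. Consider a curve
which runs over the $i$-th handle and returns within the small disk. Its push-off
has the form $\mu^jh_i\mu^k$. This is null-homologous, so $j+k=0$, and $\mu$
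commutes with $h_i$ in $\pi_K$.
\end{proof}

\subsection{Connected sums}
For $K=A\#B$, the van Kampen theorem gives:
$$\pi_K=\pi_A*_{\gen{\mu}}\pi_B,\qquad \pi'_K=\pi'_A*\pi'_B,\qquad L_K=L_A*L_B,$$
and $\rho_K$ restricts to $\rho_A$ and $\rho_B$ on the two halves of $K$. We
shall use repeatedly that a knotted sphere with group $\ZZ$ is topologically
unknotted \cite[Theorem 11.7A]{FQ}. For instance, $U$ is prime, because in any
splitting of $U$ one summand is a sphere whose group embeds in $\ZZ$.

\begin{lemma}\label{tree}
Let $K=A\#B$, and let $\tree$ be the Bass--Serre tree of the amalgam
$\pi_A*_{\gen{\mu}}\pi_B$.
\begin{enumerate}
\item A nontrivial element of $\pi'_K$ fixes no edge of $\tree$, and hence at
most one vertex.
\item Suppose $\pi_K$ retracts onto a subgroup $\pi_J$ which is the group of a
nontrivial torus knot $J$, with meridian $\mu$. Then $\pi_J$ fixes a vertex of
$\tree$.
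\end{enumerate}
\end{lemma}

\begin{proof}
Edge stabilizers are conjugates of $\gen{\mu}$, and these inject into the
abelianization of $\pi_K$. This proves (1).

The center of $\pi_J$ is generated by an element $f=\lambda\mu^k$, where
$\lambda$ is the longitude. If $f$ fixed no vertex, then $\pi_J$ would act on the
axis of $f$ by translations. The nontrivial group $\pi'_J$ would fix this axis
pointwise, contrary to (1). If $f$ fixed an edge, it would be conjugate to a power
of $\mu$ in $\pi_K$, and hence in the retract $\pi_J$. Being central, it would
equal that power, whereas $\gen{\mu,\lambda}\cong\ZZ^2$. Therefore $f$ fixes
exactly one vertex, and $\pi_J$ preserves this vertex.
\end{proof}

\section{Satellites with handles}\label{Sec-satellites}

In this section, we build knotted surfaces from generating systems of the group
of a knotted sphere. We give a criterion for them to be prime, and compute stable
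commutator lengths in their groups.

\subsection{The construction}
Let $J$ be the trefoil, with group $\pi_J$, meridian $\mu$ and longitude
$\lambda$. Its Artin spin $S_J$ is a smooth knotted sphere with the same group
and meridian. Choose an embedded circle $\ell$ in the exterior of $S_J$ which
represents $\lambda$. Circles in $S^4$ are unknotted, so the exterior of $\ell$
is a copy of $S^2\times D^2$ containing $S_J$.

Let $C$ be any smooth knotted sphere, with meridian $m\in\pi_C$. Identify this
copy of $S^2\times D^2$ with a tubular neighborhood of $C$, so that a parallel of
$\ell$ becomes $m$. The image of $S_J$ is a smooth sphere $S(C)$, a satellite
with companion $C$. Deleting a circle from a $4$-manifold does not change its
fundamental group, so:
$$\pi_{S(C)}\,=\,\pi_J*_{\lambda=m}\pi_C.$$
Since $m$ normally generates $\pi_C$ and $\lambda\in\pi'_J$, the whole of $\pi_C$
lies in $\pi'_{S(C)}$.

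\begin{definition}
Suppose that $h_1,\ldots,h_g\in\pi_C$, together with $m$, generate $\pi_C$. The
associated \emph{satellite with handles} is the smooth surface of genus $g$:
$$K(C;h_1,\ldots,h_g)\,=\,S(C)+h_1+\cdots+h_g.$$
\end{definition}

\begin{lemma}\label{group}
The group of $K=K(C;h_1,\ldots,h_g)$ is the amalgam:
$$G_C\,=\,\pi_J*_{\ZZ^2}\bigl(\gen{\mu}\times\pi_C\bigr),$$
in which $(\mu,\lambda)$ is identified with $(\mu,m)$. In particular, $\pi_C$
embeds in $G_C$. Moreover $L_K=\gen{h_1,\ldots,h_g}$, and $G_C$ retracts onto
$\pi_J$.
\end{lemma}

\begin{proof}
In $\pi_{S(C)}$, the meridian $\mu$ already commutes with $m=\lambda$. So the
relations $[\mu,h_i]=1$ of Lemma~\ref{handles} say exactly that $\mu$ centralizes
$\pi_C$, and this presents $G_C$. The same lemma gives $L_K$. The retraction is
obtained by abelianizing $\gen{\mu}\times\pi_C$ onto the edge group.
\end{proof}

\subsection{A criterion for primeness}

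\begin{proposition}\label{prime}
Let $K=K(C;h_1,\ldots,h_g)$. Suppose that no two slopes of $K$ with trivial
push-offs meet transversely in a single point. Then $K$ is prime. The hypothesis
holds if $g=2$ and $h_1,h_2$ do not commute.
\end{proposition}

\begin{proof}
The group $G_C$ is not cyclic, so $K$ is not the unknotted sphere. Suppose
$K\cong A\#B$, and let $G_C$ act on the associated tree $\tree$. By
Lemmas~\ref{tree} and~\ref{group}, $\pi_J$ fixes a vertex $p$, and
$\pi_C\leq\pi'_K$ acts with trivial edge stabilizers. The stabilizer of $p$ in
$\pi_C$ is therefore a free factor of $\pi_C$. It contains $m=\lambda$, which
normally generates $\pi_C$, so the complementary factor is trivial. Thus all of
$G_C$ fixes $p$.

It follows that one summand, say $B$, has group $\gen{\mu}$. Every curve on $B$
then has trivial push-off. By the hypothesis $B$ is a sphere, so it is unknotted.

Finally, suppose $g=2$ and that there are two slopes as in the statement. Their
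regular neighborhood is a one-holed torus on which $\rho_K$ is trivial.
Collapsing it shows that $\rho_K$ factors through the fundamental group of a
torus. Hence $L_K=\gen{h_1,h_2}$ is abelian.
\end{proof}

\subsection{A Schubert type formula}
The next statement plays the role of the companion term in
\cite[Theorem 4.9]{LNSW}. Its proof adapts the covering and capping argument of
\cite[Lemmas 4.15, 4.17]{LNSW}. For general results on vertex groups of graphs of
groups, see \cite{CH}.

\begin{proposition}\label{Schubert}
For every $q\in\pi'_C$:
$$\scl_{G_C}(q)\,=\,\scl_{\pi_C}(q).$$
\end{proposition}

\begin{proof}
The left side is at most the right side, and both vanish if $q$ has finite order.
Assume that $q$ has infinite order. Form a space $Y$ with fundamental group $G_C$
by joining the exterior of $J$ to $S^1\times X_C$ with a cylinder
$T^2\times[-1,1]$, attached according to Lemma~\ref{group}. The middle torus
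$\Theta=T^2\times\{0\}$ is $\pi_1$-injective in $Y$.

Fix $d>0$. There is a map $f:F\to Y$ from a connected oriented surface of genus
$\cl_{G_C}(q^d)$, whose only boundary component runs $d$ times around a loop in
$X_C$ representing $q$. Make $f$ transverse to $\Theta$. If a circle of
$f^{-1}(\Theta)$ bounds a disk in $F$, then its image is null-homotopic in
$\Theta$. We can then redefine $f$ on a slightly larger disk, with values in a
torus parallel to $\Theta$, and reduce the number of circles. So we may assume
that no such circle exists.

Cut $F$ along $f^{-1}(\Theta)$, and let $F_C$ be the union of the pieces on the
side of $S^1\times X_C$. No piece on either side is a disk or a sphere, so:
$$\chi_-(F_C)\,=\,-\chi(F_C)\,\leq\,-\chi(F).$$
Project $F_C$ to $X_C$. Its boundary consists of $\partial F$ and of curves
homotopic to powers $m^{k_1},\ldots,m^{k_s}$. As $q$ is null-homologous,
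$k_1+\cdots+k_s=0$.

Let $N>0$ be a common multiple of the nonzero $k_i$. Pull back the $N$-fold
cyclic covering of $X_C$ to a covering $\tilde F_C\to F_C$, possibly disconnected.
A curve with $k_i\neq0$ has $|k_i|$ preimages, each representing $m^N$ or
$m^{-N}$ according to the sign of $k_i$. The two signs occur equally often in
total, so we can join these preimages in pairs by annuli in $X_C$, respecting
orientations. This does not change $\chi_-$. Next, cap off the preimages of the
curves with $k_i=0$ by disks, which does not increase $\chi_-$. The boundary of
the resulting surface covers the loop $q$ with total degree $Nd$. By
\eqref{surfaceFormula}:
$$2\,\scl_{\pi_C}(q)\,\leq\,\frac{-N\chi(F)}{Nd}\,<\,\frac{2\,\cl_{G_C}(q^d)}{d}.$$
Letting $d\to\infty$ completes the proof.
\end{proof}

\section{Satellites of a twist spun trefoil}\label{Sec-twistSpun}

In this section, we choose a companion and prove the main result.

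\subsection{The companion}
Let $C$ be the $7$-twist spun trefoil. By \cite{Ze}, it is a smooth knotted
sphere with meridian $m$ and group:
$$\pi_C\,=\,\gen{\,m,y\mid mym=ymy,\ [m^7,y]=1\,}.$$
Write $\Gamma=\pi'_C$, and put:
$$u=ym^{-1},\qquad v=m^{-1}y,\qquad \Delta=mym,\qquad z=\Delta^{14}m^{-42}.$$
The elements $u,v,z$ have exponent sum zero, so they lie in $\Gamma$.

\begin{lemma}\label{companion}
These elements have the following properties.
\begin{enumerate}
\item $\Delta u\Delta^{-1}=u^{-1}$ and $\Delta v\Delta^{-1}=v^{-1}$, and $z$ is
central in $\pi_C$.
\item For every integer $n$, the pair $uz^n,v$ generates $\Gamma$.
\item $\scl_{\pi_C}(z)\geq\frac12$, and $\Gamma$ is not abelian.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By the braid relation, conjugation by $\Delta$ interchanges $m$ and $y$. So
it inverts $u$ and $v$, and $\Delta^2$ is central. As $m^7$ is central, so is $z$.

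(2) The group $\Gamma$ is generated by the elements $u_k=m^kum^{-k}$, where
$k\in\ZZ$. The two defining relations give:
$$u_{k+1}=u_ku_{k+2},\qquad u_{k+7}=u_k.$$
By the first, $u_0=u$ and $u_{-1}=v$ generate $\Gamma$. In the abelianization of
$\Gamma$, the first relation also makes the sequence $u_k$ periodic with period
$6$. Having period $7$ as well, it is constant, and then it is zero. Thus
$\Gamma$ is perfect. Now let $\Gamma_n=\gen{uz^n,v}$. Since
$\Gamma=\Gamma_n\gen{z}$ and $z$ is central, we have
$\Gamma=[\Gamma,\Gamma]=[\Gamma_n,\Gamma_n]\leq\Gamma_n$.

(3) Take a hyperbolic triangle with angles $\pi/2,\pi/3,\pi/7$. The rotations
through twice these angles about its vertices lift to elements of
$\widetilde{\mathrm{PSL}}(2,\RR)$ which satisfy:
$$\gamma_1^2=\gamma_2^3=\gamma_3^7=\gamma_1\gamma_2\gamma_3=\zeta,$$
where $\zeta$ generates the center \cite[Section 3]{Mil}. In particular
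$\gamma_1=\gamma_2\gamma_3$. Send $m$ to $\gamma_3$ and $y$ to
$\gamma_3^{-1}\gamma_2$. Then $mym$ goes to $\gamma_1$, and $ymy$ goes to
$\gamma_3^{-1}\gamma_2^2=\gamma_1^{-1}\zeta=\gamma_1$, and $m^7$ goes to $\zeta$.
So this defines a homomorphism on $\pi_C$. It takes $z$ to
$\zeta^7\zeta^{-6}=\zeta$.

The group $\widetilde{\mathrm{PSL}}(2,\RR)$ acts on the line, with $\zeta$ as a
unit translation. In the group of increasing homeomorphisms of the line which
commute with this translation, $\scl$ is half the absolute value of the
translation number \cite[Theorem 2.43]{Ca}. Hence $\scl_{\pi_C}(z)\geq\frac12$.
In particular the perfect group $\Gamma$ is nontrivial, so it is not abelian.
\end{proof}

\subsection{Infinitely many prime decompositions}
Put $\kappa=2\,\scl_{\pi_C}(z)\geq1$. By Lemma~\ref{companion}~(2), for each
integer $n\geq0$ we may form the smooth surface of genus two:
$$K_n\,=\,K(C;\,uz^n,\,v).$$
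Let $b\subset K_n$ be the belt circle of the first handle.

\begin{theorem}\label{main}
The surfaces $K_n$ are prime, and $K_n\#U\approx K_0\#U$ for all $n\geq0$. For
every nonseparating slope $c\subset K_n$:
$$\norm{c}_{K_n}\,=\,\kappa\,n\,|c\cdot b|,$$
where $c\cdot b$ is the algebraic intersection number. In particular, no two of
the pairs $(S^4,K_n)$ are homeomorphic.
\end{theorem}

Since $U$ is prime, adding further copies of $U$ gives:

\begin{corollary}\label{infinitelyMany}
For every $g\geq3$, some smooth knotted surface of genus $g$ has infinitely many
prime decompositions. The cancellation law fails for connected sums of oriented
surfaces in $S^4$, both smoothly and topologically.
\end{corollary}

The proof of Theorem~\ref{main} needs one more fact, which is special to genus
two.

\begin{lemma}\label{reversible}
Let $H$ be a handlebody of genus two, and let $w(x_1,x_2)\in\FF_2$ be represented
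by a nonseparating simple closed curve $c\subset\partial H$. Then $w(u,v)$ is
conjugate to its inverse in $\pi_C$.
\end{lemma}

\begin{proof}
The half turn of $H$ about an axis passing through both handles sends each $x_i$
to $x_i^{-1}$. On $\partial H$ it is the hyperelliptic involution, which carries
every oriented nonseparating simple closed curve to its reverse, up to isotopy
\cite{HS}. Thus $w(x_1^{-1},x_2^{-1})$ is conjugate to $w(x_1,x_2)^{-1}$ in
$\FF_2$. On the other hand, $w(u^{-1},v^{-1})=\Delta\,w(u,v)\,\Delta^{-1}$ by
Lemma~\ref{companion}~(1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Lemmas~\ref{group} and~\ref{companion}, $L_{K_n}=\Gamma$ for every $n$, and
this group is not abelian. So $K_n$ is prime by Proposition~\ref{prime}. Since
$u\in L_{K_n}$ and $uz^n\in L_{K_0}$, Lemma~\ref{handles} gives:
$$K_n\#U\,\approx\,K_n+u\,\approx\,S(C)+uz^n+v+u\,\approx\,K_0+uz^n\,\approx\,K_0\#U.$$

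Let $c\subset K_n$ be a nonseparating slope, representing $w\in\FF_2$. The
exponent sum $k$ of $x_1$ in $w$ is $\pm\,c\cdot b$. Put $e=w(u,v)$. By
Lemma~\ref{words} and the centrality of $z$:
$$\rho_{K_n}(c)\,=\,w(uz^n,v)\,=\,e\,z^{nk}.$$
Lemma~\ref{reversible} provides $\beta\in\pi_C$ with
$\beta e\beta^{-1}=e^{-1}$. For every $j>0$ we then have:
$$(e\,z^{nk})^{2j}\,=\,\bigl(e^j\beta e^{-j}\beta^{-1}\bigr)\,z^{2jnk}.$$
Hence the commutator lengths of $(ez^{nk})^{2j}$ and $z^{2jnk}$ in $\pi_C$ differ
by at most one. Dividing by $2j$ and passing to the limit gives
$\scl_{\pi_C}(ez^{nk})=n|k|\,\scl_{\pi_C}(z)$. By Proposition~\ref{Schubert}:
$$\norm{c}_{K_n}\,=\,2\,\scl_{G_C}(ez^{nk})\,=\,2\,\scl_{\pi_C}(ez^{nk})\,=\,\kappa\,n\,|c\cdot b|.$$

Some nonseparating slope meets $b$ exactly once. So for $n>0$, the least positive
seminorm of a nonseparating slope of $K_n$ is $\kappa n$, while for $n=0$ there
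is no positive value. This distinguishes the pairs $(S^4,K_n)$.
\end{proof}

\begin{remark}
The invariant forgets $n$ once $U$ is added. Indeed, $K_n\#U\approx K_n+h$ for
every $h\in\Gamma$, so the seminorms of the nonseparating slopes of $K_n\#U$ are
all the numbers $2\,\scl_{\pi_C}(h)$ with $h\in\Gamma$.
\end{remark}

\section{Miscellaneous examples}\label{Sec-misc}

In this section, we show that two weaker forms of uniqueness fail as well.

\subsection{Decompositions without unknotted summands}
Let $J_1$ and $J_2$ be the torus knots of types $(2,3)$ and $(2,5)$, with
longitudes $\lambda_1,\lambda_2$ and Artin spins $S_1,S_2$. Let $R$ be Fox's
smooth knotted sphere \cite[Example 10]{Fo}, oriented so that:
$$\pi_R\,=\,\gen{\,\mu,a\mid \mu a\mu^{-1}=a^2\,}.$$
For $i=1,2$, define smooth tori:
$$T_i\,=\,S_i+\lambda_i,\qquad T_i^*\,=\,(S_i\#R)+\lambda_ia^5.$$

\begin{theorem}\label{exchange}
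The tori $T_1,T_2,T_1^*,T_2^*$ are prime, their groups are pairwise
nonisomorphic, and:
$$T_1^*\#T_2\,\approx\,T_1\#T_2^*.$$
For every $g\geq2$, there is a smooth, stably irreducible surface of genus $g$
with two prime decompositions whose factors differ even in their groups.
\end{theorem}

\begin{proof}
Since $\mu$ commutes with $\lambda_i$ and conjugates $a^5$ to $a^{10}$, the
relation $[\mu,\lambda_ia^5]=1$ is equivalent to $a^5=1$. Let $\Phi$ be the
quotient of $\pi_R$ by this relation, so that $\Phi=(\ZZ/5)\rtimes\gen{\mu}$ with
$\mu$ acting as multiplication by $2$. By Lemma~\ref{handles}:
$$\pi_{T_i}=\pi_{J_i},\qquad \pi_{T_i^*}=\pi_{J_i}*_{\gen{\mu}}\Phi,\qquad
L_{T_i}=L_{T_i^*}=\gen{\lambda_i}\cong\ZZ.$$
The commutator subgroups of the four groups abelianize to $\ZZ^2$, $\ZZ^4$,
$\ZZ^2\oplus\ZZ/5$ and $\ZZ^4\oplus\ZZ/5$. So the groups are pairwise
nonisomorphic.

Put $S=S_1\#S_2\#R$. Once either handle $\lambda_ia^5$ has been attached to $S$,
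the element $a^5$ is trivial. It may then be inserted in the other handle, or
deleted from it, by Lemma~\ref{handles}. Therefore:
\begin{align*}
T_1^*\#T_2\,\approx\,S+\lambda_1a^5+\lambda_2
&\,\approx\,S+\lambda_1a^5+\lambda_2a^5\\
&\,\approx\,S+\lambda_1+\lambda_2a^5\,\approx\,T_1\#T_2^*.
\end{align*}

To prove primeness, let $T$ be $T_i$ or $T_i^*$. Suppose $T\cong A\#B$, where $A$
is a torus and $B$ is a sphere. Then $\lambda_i\in L_T=L_A$ fixes the vertex of
$\tree$ whose stabilizer is $\pi_A$. The group $\pi_T$ retracts onto $\pi_{J_i}$.
By Lemma~\ref{tree}, $\pi_{J_i}$ fixes some vertex and $\lambda_i$ fixes only
one, so $\pi_{J_i}\leq\pi_A$. The retraction $\pi_T\to\pi_B$ kills $\pi'_A$, and
hence $\pi'_{J_i}$. Thus $\pi_B$ is a quotient of $\Phi$ with abelianization
$\ZZ$, which leaves the possibilities $\ZZ$ and $\Phi$.

For a knotted sphere $B$, the torsion subgroup of the abelianization of $\pi'_B$
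carries a nonsingular $\QQ/\ZZ$-valued pairing which is preserved by the meridian
(\cite{Fa,Le}; see \cite[Chapter 14]{Hi} for the locally flat setting). On
$\ZZ/5$, multiplication by $2$ multiplies any pairing by $4$, so it preserves no
nonsingular one. Hence $\pi_B\cong\ZZ$, and $B$ is unknotted.

Finally, add $g-2$ copies of $T_1$ to both decompositions. The resulting surface
$K$ has genus $g$, and $L_K$ is free of rank $g$. Adding unknotted tori does not
change $L_K$. The fundamental group of a closed orientable surface of genus less
than $g$ has no free quotient of rank $g$, since such a quotient gives a
$g$-dimensional isotropic subspace of the first rational cohomology. So $K$ is
stably irreducible.
\end{proof}

\subsection{Decompositions of different lengths}
Write $kU$ for the connected sum of $k$ unknotted tori.

\begin{theorem}\label{lengths}
For every $g\geq3$, there are smooth prime surfaces $K$ of genus $g$ and $K'$ of
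genus two such that:
$$K\#U\,\approx\,K'\#(g-1)U.$$
Thus a sum of two primes can also be a sum of $g$ primes, and a prime surface
need not be stably irreducible.
\end{theorem}

The proof occupies the rest of this subsection. We shall arrange that a slope of
$K$ has trivial push-off only if it is null-homotopic in the handlebody. Call a
reduced word in $\FF_g$ \emph{full} if every reduced word of length two occurs in
it. The inverse of a full word is full. The following lemma is a variant of Otal's
planarity criterion \cite{Ot}.

\begin{lemma}\label{planar}
Let $H$ be a handlebody of genus $g\geq3$. No simple closed curve
$c\subset\partial H$ represents a full, cyclically reduced word
$w\in\FF_g=\pi_1(H)$.
\end{lemma}

\begin{proof}
Suppose that $c$ does. Let $\FF_g$ act on $S^2$ as a classical Schottky group,
with limit set $\Lambda$ and with $(S^2-\Lambda)/\FF_g=\partial H$. Identify
$\Lambda$ with the set of infinite reduced words, and let $\Lambda_s$ consist of
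those which begin with $s$. Each lift of $c$ is an open arc in $S^2-\Lambda$
joining the two fixed points of a conjugate of $w$. Call its closure a
\emph{leaf}. Distinct leaves have disjoint interiors.

Let $s$ be a reduced word, possibly empty, and let $p\neq p'$ be letters such that
$sp$ and $sp'$ are reduced. Since $p^{-1}p'$ occurs in $w$, a translate of the
axis of $w$ in the Cayley tree passes through $sp$, $s$ and $sp'$. Therefore:
\begin{equation}\label{joined}
\text{some leaf joins }\Lambda_{sp}\text{ to }\Lambda_{sp'}.
\end{equation}
For each letter $p$, let $Z_p$ be the union of $\Lambda_p$ and of all the leaves
with both ends in $\Lambda_p$. These $2g$ sets are pairwise disjoint.

Each $Z_p$ is compact. To see this, let $P$ be the standard compact fundamental
domain in $S^2-\Lambda$. By periodicity, there is a constant $d$ such that a leaf
meets the tile $sP$ only if $s$ is within distance $d$ of the corresponding axis.
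So the leaves in $Z_p$ meet only tiles $sP$ for which $s$ begins with $p$ or has
length at most $d$. The closure of the union of these tiles meets $\Lambda$ only
in $\Lambda_p$. Moreover, the lifts of $c$ form a locally finite family of closed
subsets of $S^2-\Lambda$. Hence $Z_p$ is closed.

Each $Z_p$ is connected. Indeed, let $\varphi:Z_p\to\{0,1\}$ be continuous. By
compactness, $\varphi$ is constant on $\Lambda_s$ for all sufficiently long words
$s$ beginning with $p$. If $s$ begins with $p$ and $\varphi$ is constant on each
of the sets $\Lambda_{sp'}$ which partition $\Lambda_s$, then it is constant on
$\Lambda_s$ by \eqref{joined}. By downward induction $\varphi$ is constant on
$\Lambda_p$, and hence on $Z_p$.

Choose five of these sets, say $Z_1,\ldots,Z_5$. By \eqref{joined}, there is a
leaf $\ell_{ij}$ from $Z_i$ to $Z_j$ for each pair $i<j$. Choose pairwise disjoint
connected open neighborhoods $N_i$ of the $Z_i$, so small that $N_i$ misses
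$\ell_{jk}$ whenever $i\neq j,k$. Map the complete graph on five vertices to
$S^2$, sending the $i$-th vertex into $N_i$ and the edge $ij$ into
$N_i\cup\ell_{ij}\cup N_j$. Disjoint edges have disjoint images. This remains true
for a close piecewise geodesic approximation, which misses a point of $S^2$.
However, by the van Kampen--Flores theorem \cite[Theorem 5.1.1]{Mat}, under any
map of this graph to the plane, the images of some two disjoint edges meet.
\end{proof}

\begin{lemma}\label{smallCancellation}
For every $g\geq3$, there are a smooth knotted sphere $C$ and an epimorphism
$\FF_g\to\pi_C$ with the following properties. The group $\pi_C$ is generated by
two elements, and every nontrivial reduced word in the kernel is full.
\end{lemma}

\begin{proof}
Fix a full word $W$ which begins and ends with $x_2$. Take an integer
$E>|W|+101g$, and distinct integers $e(i,j)\in[E,2E]$ for $2\leq i\leq g$ and
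$0\leq j\leq100$. Define the cyclically reduced words:
$$r_i\,=\,x_i^{-1}\,x_1^{e(i,0)}\,W\,x_1^{e(i,1)}\,W^{-1}\,x_1^{e(i,2)}\,\cdots\,
W\,x_1^{e(i,99)}\,W^{-1}\,x_1^{e(i,100)},$$
in which $W$ and $W^{-1}$ alternate. The group
$Q=\gen{x_1,\ldots,x_g\mid r_2,\ldots,r_g}$ is generated by $x_1$ and $W$.

Each displayed power of $x_1$, with its two neighboring letters, occurs in only
one position among the cyclic words $r_i^{\pm1}$. So a piece of this presentation
has length at most $4E+|W|<5E$. As $|r_i|>101E$, the condition $C'(1/6)$ holds.
By Greendlinger's lemma \cite[Chapter V, Theorem 4.4]{LS}, a nontrivial reduced
word which is trivial in $Q$ contains more than half of a cyclic permutation of
some $r_i^{\pm1}$. It then contains $W$ or $W^{-1}$, so it is full.

We realize $Q$ by Kervaire's construction \cite{Ker}. Let $V$ be an orientable
smooth $5$-manifold made of a $0$-handle, $g$ handles of index one, and
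$2$-handles along $r_2,\ldots,r_g$. Then $\pi_1(\partial V)\cong\pi_1(V)\cong Q$.
Attach one more $2$-handle along $x_1$. It cancels the first $1$-handle. After
this cancellation, the attaching circle for $r_i$ represents $x_i^{-1}$.
Homotopic systems of circles in a $4$-manifold are isotopic, so the other handles
cancel too, and the union is the standard $5$-ball. The belt sphere $C$ of the
extra $2$-handle is therefore a smooth sphere in $S^4$. Its exterior is the
exterior of a circle in $\partial V$, so $\pi_C\cong Q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{lengths}]
Take $C$ from Lemma~\ref{smallCancellation}. Let $h_1,\ldots,h_g$ and $h$ be the
images in $\pi_C$ of $x_1,\ldots,x_g$ and of the word $W$ above. Put:
$$K\,=\,K(C;h_1,\ldots,h_g),\qquad K'\,=\,K(C;h_1,h).$$
Then $L_K=L_{K'}=\pi_C$, so Lemma~\ref{handles} gives:
$$K\#U\,\approx\,K+h\,\approx\,K'+h_2+\cdots+h_g\,\approx\,K'\#(g-1)U.$$

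The word $[x_1,x_2]$ is not full, so $\pi_C$ is not abelian, and $K'$ is prime by
Proposition~\ref{prime}. Now let $c\subset K$ be a slope with trivial push-off.
By Lemmas~\ref{words} and~\ref{group}, its cyclically reduced word lies in the
kernel of $\FF_g\to\pi_C$. By Lemmas~\ref{planar} and~\ref{smallCancellation},
this word is empty, so $c$ is null-homologous in the handlebody. Any two such
slopes have algebraic intersection number zero. Hence $K$ is prime by
Proposition~\ref{prime}.
\end{proof}

\section{Further questions}\label{Sec-questions}

All our isotopies trade one handle against another, so they require genus at
least two. The first question concerns the cases which remain.

\begin{question}
Is the prime decomposition of a knotted sphere, or of a knotted torus, unique?
\end{question}

On a torus, every primitive homology class is a slope, so the seminorms of slopes
are determined by the peripheral subgroup. A different invariant would be needed
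for the next question. One candidate is the genus of a slope, defined in
\cite{LNSW} by means of embedded surfaces.

\begin{question}
Can a knotted surface of genus two have infinitely many prime decompositions?
\end{question}

\begin{question}
Can a stably irreducible surface have infinitely many prime decompositions?
\end{question}

\end{document}
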